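\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sz}[1]{\lVert #1\rVert}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\fusion}[3]{\binom{#3}{#1\;#2}}

\begin{document}
\title[Unitary braided categories and vertex operator algebras]{Every unitary braided fusion category is a category of modules over a vertex operator algebra}
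\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CC$ be a unitary braided fusion category, for instance a unitary modular tensor category, and let $c>1$ be a real number. We construct a simple self-dual vertex operator algebra (VOA) $V$ of CFT-type and central charge $c$, together with a semisimple full subcategory of ordinary $V$-modules which carries the braided tensor structure of Huang-Lepowsky-Zhang and is ribbon equivalent to $\CC$. This solves the genus-zero part of the reconstruction problem for all unitary categories. The VOA $V$ is not $C_2$-cofinite. Its correlation functions are built by induction, using a vanishing theorem on $\Mb_{0,n}$ which is uniform in $n$.
\end{abstract}

\maketitle

\section{Introduction}

Intertwining operators make suitable categories of modules over a vertex operator algebra (VOA) into braided tensor categories \cite{HLZ}. For a strongly rational VOA, the result is a modular tensor category \cite{H08}. Semisimple braided categories also arise from VOAs which are neither rational nor $C_2$-cofinite. For a class of such VOAs, Cui and Liu \cite{CL26} recently computed the tensor product and the braiding in terms of modules over the Zhu algebra. In this paper, we ask which braided categories arise from VOAs, and we show that all unitary ones do.

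The question goes back to Moore and Seiberg \cite{MS89}, and it is known as the reconstruction problem. In its strongest form, it asks for a strongly rational VOA with a given modular tensor category of modules, see \cite[Problem~3.4]{Ho03} and \cite{DLRW26}. Any solution must first solve the problem in genus zero. That is, it must produce a VOA and a family of modules whose intertwining operators have the given fusion rules, fusing matrices and braiding matrices. We solve this genus-zero problem, using nothing about the category except its unitarity.

\subsection{Main theorems}

Throughout, $\CC$ is a semisimple rigid $C^*$-tensor category with simple unit, a unitary braiding $\beta$, and at most countably many simple objects $X_k$, $k\in\Lambda$. We take $\CC$ to be strict. We write $X_0$ for the unit, $X_{\bar k}$ for the dual of $X_k$, and $\theta_k$ for its twist.

Our first theorem constructs the VOA, its modules, and the intertwining operators (see Section~\ref{sec:voa}).

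\begin{thmA}
Let $c>1$ and $N\geq16$ be real numbers. There exists a simple self-dual VOA $V$ of CFT-type and central charge $c$, equal to its Virasoro subalgebra in weights less than $N$, with the following properties. It has pairwise non-isomorphic irreducible ordinary modules $M^k$, $k\in\Lambda$, with $M^0=V$, $(M^k)'\cong M^{\bar k}$, and $e^{2\pi iL(0)}=\theta_k$ on $M^k$. There are linear maps
\begin{equation}\label{eq:Yf}
\Hom_\CC(X_i\otimes X_j,X_k)\to I\fusion{M^i}{M^j}{M^k},\qquad f\mapsto\Y_f,
\end{equation}
which send the identity of $X_0\otimes X_k$ to $Y_{M^k}$ and satisfy the following.
\begin{enumerate}
\item Products and iterates of the $\Y_f$ converge absolutely in the usual domains. If $\sum f\circ(\id\otimes g)=\sum f'\circ(g'\otimes\id)$ in $\CC$, then for $z_1>z_2>z_1-z_2>0$,
\[
\sum\Y_f(m_1,z_1)\Y_g(m_2,z_2)m_3=\sum\Y_{f'}\bigl(\Y_{g'}(m_1,z_1-z_2)m_2,z_2\bigr)m_3.
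\]
\item $\Y_{f\circ\beta}(m_1,z)m_2=e^{zL(-1)}\Y_f(m_2,e^{\pi i}z)m_1$.
\end{enumerate}
\end{thmA}

The tensor product of modules is defined by all intertwining operators, and not by a chosen family. Our second theorem says that there are no others (see Section~\ref{sec:fusion}). Let $\DD$ be the full subcategory of $V$-modules formed by the finite direct sums of the $M^k$.

\begin{thmB}
The maps \eqref{eq:Yf} are isomorphisms. The $P(z)$-tensor products and the associativity isomorphisms of Huang-Lepowsky-Zhang exist in $\DD$, and $X_k\mapsto M^k$ extends to an equivalence of ribbon categories $\CC\simeq\DD$.
\end{thmB}

\subsection{Relation to earlier work and proofs of the main theorems}

Earlier realizations start from a special description of the category. Pointed modular categories come from lattice VOAs, and quantum group categories come from affine VOAs \cite{F96}. Twisted doubles of finite groups were treated by Evans and Gannon using orbifolds \cite{EG22}. Haagerup VOAs were found only recently, see \cite{A26,DJX26}. Dong, Li, Ren and Wang \cite{DLRW26} realized the reverse categories of several families of VOAs by cosets and extensions. We know of no earlier construction which applies to an arbitrary unitary modular tensor category, even without rationality.

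The closest general result that we know is in the theory of subfactors: Popa \cite{P95} realized every standard invariant by a subfactor which need not be hyperfinite. Theorems A and B play the same role for VOAs. The structure in Theorem A is an intertwining operator algebra in the sense of Huang \cite{H97}, and we recover it from its correlation functions in the manner of Gaberdiel and Goddard \cite{GG00}.

To prove Theorem A, we regard an $n$-point function as a section of a vector bundle on $\Mb_{0,n}$, whose monodromy is given by $\CC$. The functions already constructed prescribe its expansions along the boundary up to some order. This order must grow, since the weight spaces of $V$ must be finite-dimensional. It must not grow too fast, since the boundary data have to extend. We assign the order $\log\sum e^{\Delta_i}$ to a cluster of fields of weights $\Delta_i$. The resulting divisor is sufficiently ample for every $n$, see Lemma~\ref{lm:ample}. The obstruction then vanishes by the Kodaira-type theorem for unitary local systems \cite{T87,Dem}. We also adjoin a dual field for every composite field. This keeps the invariant form non-degenerate during the induction.

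To prove Theorem B, we apply the same vanishing theorem again. It yields fields of large weight in $V$ with a prescribed leading action on three given module vectors, see Proposition~\ref{prop:interp}. Their Ward identities determine every three-point conformal block.

\subsection{Examples and scope}

The theorems apply to the Drinfeld center of every unitary fusion category, and hence to the quantum double of every finite-depth subfactor, such as the extended Haagerup subfactor. They also apply to the reverse of every unitary modular tensor category. Taking bottom degrees identifies $\CC$ with a full subcategory of the finite-dimensional modules over the Zhu algebra $A(V)$.

We do not solve the strongly rational form of the reconstruction problem. Our VOAs are not $C_2$-cofinite, see Remark~\ref{rem:growth}, and their central charge is unrelated to $\CC$. The universal property of the tensor product is taken in $\DD$, as in \cite{HLZ}. We do not claim that $\DD$ contains all ordinary modules, that its objects are $C_1$-cofinite, or that $V$ is unitary.

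Section~2 introduces blocks and words, and Section~3 proves the extension theorem on $\Mb_{0,n}$. In Section~4, we construct the correlation functions. Theorems A and B are proved in Sections~5 and~6.

\section{Preliminaries}

We use the terminology of \cite{FHL93,CL26} for VOAs, ordinary modules and intertwining operators. \emph{Primary} means homogeneous and annihilated by $L(n)$ for all $n>0$.

\subsection{Blocks attached to $\CC$}

A \emph{label} is a symbol $\phi$ with a \emph{sector} $k(\phi)\in\Lambda$ and a real \emph{weight} $\Delta_\phi$, such that $e^{2\pi i\Delta_\phi}=\theta_{k(\phi)}$. Distinct labels may have the same sector and weight. For a finite labelled set $I$, put $\Delta_I=\sum_{i\in I}\Delta_i$, and let $\Conf_I\subset\C^I$ be the space of configurations of distinct points.

The braiding defines a locally constant family of objects $X_z$ on $\Conf_I$, see \cite{BK01}. For real $z_1>\dots>z_n$, we have $X_z=X_{k(1)}\otimes\dots\otimes X_{k(n)}$. The spaces $\Hom(X_z,X_k)$ form a unitary local system. We orient it so that a counterclockwise half-turn of two points carries $f$ to $f\circ\beta$. A full rotation of all points then acts by $\theta_k/\prod\theta_{k(i)}$. When the points form small clusters, $X_z$ is canonically the tensor product of the objects of the clusters, compatibly with iteration.

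\begin{df}
A \emph{block} on $I$, of sector $k$ and weight $w$, is a holomorphic section $F$ of the dual of $\Hom(X_z,X_k)$ which has moderate growth and is homogeneous of degree $w-\Delta_I$. Thus each locally constant $f$ gives a holomorphic function $F(f;z)$. We denote the space of such blocks by $\F_I^k(w)$. A block is \emph{symmetric} if it is invariant under the label-preserving permutations of $I$.
\end{df}

Let $I=\bigsqcup_{\alpha\in A}I_\alpha$, where empty parts are allowed, and put $z_i=\xi_\alpha+t_\alpha\zeta_i$ for $i\in I_\alpha$. Decompose the local system according to the sectors $k_\alpha$ of the clusters. On each summand the monodromy in $t_\alpha$ is a scalar. Hence $F$ has a convergent expansion in powers $t_\alpha^{w_\alpha-\Delta_{I_\alpha}}$, with $w_\alpha$ bounded below. The coefficients have moderate growth by Cauchy's formula. They are therefore algebraic sections \cite{D70}, and lie in the algebraic tensor products
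\begin{equation}\label{eq:cluster}
\F_A^k(w)\otimes\bigotimes_{\alpha\in A}\F_{I_\alpha}^{k_\alpha}(w_\alpha).
\end{equation}
Here $\alpha\in A$ has sector $k_\alpha$ and weight $w_\alpha$. Expanding successively in nested or disjoint clusters gives the same result in any order. We say that $F$ has \emph{weights $\geq\gamma$ on $S\subseteq I$} if only weights $\geq\gamma$ occur for the cluster $S$.

A \emph{vacuum block} is an element $Z\in\F_I^0(0)$ annihilated by $\sum_i\bigl(z_i^{n+1}\partial_i+(n+1)\Delta_iz_i^n\bigr)$ for $n=-1,0,1$. Since $\CC$ is ribbon, vacuum blocks live on configurations in $\mathbb P^1$ \cite{BK01}. Sending a point with label $\phi$ to $\infty$ identifies them with the translation invariant blocks of sector $\overline{k(\phi)}$ and weight $\Delta_\phi$ on the remaining points. We write this block as $Z(\phi^\infty,\dots)$. The lowest weights of a vacuum block on $S$ and on $I\setminus S$ are equal.

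\subsection{Words}

A \emph{word} on $I$, of sector $k$ and weight $w$, is a linear functional on $\F^k_I(w)$. Applying words $x_\alpha$ to the last factors of \eqref{eq:cluster} gives a block $F(x_1,\dots,x_n)\in\F_A^k(w)$. For a word $u$ on $A$, the \emph{composite word} $u(x_1,\dots,x_n)$ on $I$ is the functional $F\mapsto u(F(x_1,\dots,x_n))$. A label is regarded as a word on one point.

The compatibility of expansions says that $F(u(x_1,\dots,x_m),y_1,\dots,y_n)$ is obtained from $F(x_1,\dots,x_m,y_1,\dots,y_n)$ by applying $u$ to the cluster of the first $m$ points. In particular, the latter block vanishes if and only if the former vanishes for all $u$.

\subsection{Virasoro Ward identities}

Fix $c>1$, and let $\omega$ be a distinguished label of sector $0$ and weight $2$. The \emph{content} of a word is its labelled set with the points labelled $\omega$ removed. A word without such points is \emph{plain}.

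A translation invariant block $F$ without $\omega$-points extends to any number of $\omega$-points by the Ward recursion \cite{BPZ84}. To insert $\omega$ at $t$, one applies
\[
\sum_i\Bigl(\frac{\Delta_i}{(t-z_i)^2}+\frac{\partial_i}{t-z_i}\Bigr).
\]
For each earlier $\omega$-point $z_j$, one then adds $\frac c2(t-z_j)^{-4}$ times the block with $z_j$ omitted. The result is symmetric in the $\omega$-points, and we still denote it by $F$.

Call a block without $\omega$-points \emph{admissible} if it is symmetric, translation invariant, and has weights $\geq0$ on all subsets. A linear combination $x$ of words of content $B$ is \emph{null} if $F(x,y_1,\dots,y_n)=0$ for all admissible $F$ and all words $y_j$. Let $W_B$ be the span of the words of content $B$ modulo null elements. It depends only on the isomorphism class of $B$, and composition of words descends to these spaces.

We use the following standard consequences of the recursion.
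\begin{enumerate}
\item[(W1)] Composition with $\omega$ makes $W_B$ a Virasoro module of central charge $c$, graded by $L(0)$, with weights $\geq0$. The plain words generate $W_B$. They are stable under $L(n)$ for $n\geq-1$, and $L(-1)$ acts as the derivative.
\item[(W2)] $F(\omega,x_1,\dots,x_n)$ is rational in the position $t$ of $\omega$ and vanishes at $t=\infty$. Its only poles are at the positions $z_\alpha$ of the $x_\alpha$, where its expansion is $\sum_mF(\dots,L(m)x_\alpha,\dots)(t-z_\alpha)^{-m-2}$.
\end{enumerate}

Suppose that admissible vacuum blocks $Z_I$ are given for some contents $I$, and denote them all by $Z$. Fix nonzero morphisms $\ev_k:X_{\bar k}\otimes X_k\to X_0$. For words $y,x$ of sectors $\bar k,k$, put
\begin{equation}\label{eq:form}
\pr yx=Z\bigl(e^{L(1)}e^{\pi iL(0)}y,\ e^{-L(1)}x\bigr)(\ev_k;1,0).
\end{equation}
For other pairs of sectors the form is zero. This is the correlation function with $y$ at $\infty$ and $x$ at $0$, cf.\ \cite[Section~5]{FHL93}. It satisfies $\pr{y}{L(n)x}=\pr{L(-n)y}{x}$, so different weights are orthogonal. It is symmetric up to a nonzero factor depending only on $k$. Moreover, $x$ is orthogonal to $W_B$ if and only if $Z(x,y_1,\dots,y_n)=0$ for all words $y_j$ of total content $B$.

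\section{Extension of blocks from the boundary of $\Mb_{0,n}$}

The aim of this section is Proposition~\ref{prop:ext}, which extends compatible boundary expansions to a block. We first establish the required positivity.

\subsection{An ample divisor}

Let $|I|\geq4$. On $\Mb_{0,I}$ we have the nef cotangent classes $\psi_i$ and the boundary divisors $\delta_S=\delta_{I\setminus S}$, with sum $\delta$. The class $\kappa=K+\delta=\sum\psi_i-\delta$ is ample. For distinct $i,j,l$, we have
\begin{equation}\label{eq:psi}
\psi_i+\psi_j=\sum_{i\in S,\ j\notin S}\delta_S,\qquad \psi_i=\sum_{i\notin S,\ j,l\in S}\delta_S.
\end{equation}
See \cite{K93,KM13} for these facts. Define the \emph{size} of a set with weights $\Delta_i$ by
\[
\sz S=\sum_{i\in S}e^{\Delta_i}.
\]

\begin{lm}\label{lm:ample}
Let $\Delta_i\geq16$, $i\in I$, be real numbers, and put $\gamma(S)=\log\min(\sz S,\sz{I\setminus S})$. Let $L=\sum\Delta_i\psi_i-\sum\gamma(S)\delta_S$. Then $L-\kappa$ is ample.
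\end{lm}

\begin{proof}
Let $f$ be a function on the nonempty proper subsets of $I$ with $f(S)=f(I\setminus S)$. Put $D_f=\sum f(\{i\})\psi_i-\sum f(S)\delta_S$, so that $D_1=\kappa$.

We first show that $7\kappa+D_f$ is nef if $|f|\leq1$. The argument is the usual induction over boundary strata, cf.\ \cite{KM13}. The conormal class of $\delta_S$ is the sum of the two cotangent classes at the node. Hence $D_f$ restricts on $\delta_S$ to a sum of two classes of the same form, and $\kappa$ restricts to the sum of the two classes $\kappa$. We may therefore test on a curve which meets the interior. On such a curve all $\psi_i$ and $\delta_S$ have nonnegative degree. With $n=|I|$, \eqref{eq:psi} gives
\[
\sum\psi_i=\sum\frac{|S|(n-|S|)}{n-1}\,\delta_S,
\]
and all coefficients are at least $4/3$. So $\deg\delta\leq3\deg\kappa$ and $\deg\sum\psi_i\leq4\deg\kappa$, as required.

For $J\subseteq I$, let $f_J(S)=1$ if both $S$ and $I\setminus S$ meet $J$, and $f_J(S)=0$ otherwise. If $|J|\geq4$, then $D_{f_J}$ is the pullback of $\kappa$ from $\Mb_{0,J}$. Otherwise it is zero by \eqref{eq:psi}. In both cases it is nef.

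Choose $J$ at random, including each $i$ independently with probability $1-\exp(-ue^{\Delta_i-16})$. Integrate the expectation of $f_J$ against $du/u$ over $(0,1]$, and call the result $f$. Then $D_f$ is nef. With $s=e^{-16}\sz S$ and $s'=e^{-16}\sz{I\setminus S}$, we have
\[
f(S)=\int_0^1(1-e^{-us})(1-e^{-us'})\frac{du}u=E(s)+E(s')-E(s+s'),
\]
where $E(s)=\int_0^s(1-e^{-v})\,dv/v$. For $s\geq1$ we have $0<E(s)-\log s<1$. Also $ss'/(s+s')$ lies between $\frac12\min(s,s')$ and $\min(s,s')$. Thus $\gamma=16+f+\epsilon$ with $|\epsilon|\leq2$. It follows that
\[
L-\kappa=\kappa+D_f+(14\kappa+D_\epsilon)+\sum_i\bigl(\Delta_i-\gamma(\{i\})\bigr)\psi_i.
\]
The first term is ample and the others are nef.
\end{proof}

\subsection{Vanishing and extension}

Let $\E$ be a unitary local system on $\mathcal M_{0,I}$. Near a boundary point, let $t_S$ be local equations of the divisors $\delta_S$ through it. In a flat eigenbasis of the local monodromy, a holomorphic section is a series of monomials $\prod t_S^{\nu_S}$ with real exponents. Given real numbers $\alpha_S$, let $\E^{\geq\alpha}$ be the vector bundle on $\Mb_{0,I}$ whose sections involve only monomials with $\nu_S\geq\alpha_S$ for all $S$.

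The next lemma is a form of a known vanishing theorem \cite{T87}. We include the $L^2$ argument, following Nadel \cite{N90}.

\begin{lm}\label{lm:vanish}
If $-\sum\alpha_S\delta_S-\kappa$ is ample, then $H^1(\Mb_{0,I},\E^{\geq\alpha})=0$.
\end{lm}

\begin{proof}
For small $\epsilon>0$, the class $-K-\sum(\alpha_S+1-\epsilon)\delta_S$ contains a K\"ahler form $\eta$. So $K^{-1}$ has a metric which is locally a smooth metric times $\prod|t_S|^{-2(\alpha_S+1-\epsilon)}$, and whose curvature on $\mathcal M_{0,I}$ is $\eta$. Then $\E\otimes K^{-1}$ has curvature $\eta\otimes\id$.

Put $d=\dim\mathcal M_{0,I}$. Consider the sheaves on $\Mb_{0,I}$ of $(d,q)$-forms on $\mathcal M_{0,I}$, with values in $\E\otimes K^{-1}$, which are locally square integrable together with their $\bar\partial$. On a Stein open subset of $\mathcal M_{0,I}$, every $\bar\partial$-closed square integrable form with $q\geq1$ is $\bar\partial$ of a square integrable form \cite[Theorem~VIII.6.1]{Dem}. This applies to polydiscs minus the boundary, and to $\mathcal M_{0,I}$ itself. Hence these sheaves are a fine resolution of the sheaf of square integrable holomorphic sections, and that sheaf has no higher cohomology.

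A monomial is square integrable if and only if $\nu_S>\alpha_S-\epsilon$ for all $S$. For small $\epsilon$, this means $\nu_S\geq\alpha_S$.
\end{proof}

Let $B$ be a labelled set with $|B|\geq3$, and fix a sector $k$ and a weight $w$. The boundary divisors of $\Mb_{0,B\sqcup\{\infty\}}$ correspond to the subsets $S\subsetneq B$ with $|S|\geq2$. Fix a real number $\gamma(S)$ for each of them.

A \emph{principal part at $S$} is a finite sum $P_S$ of tensors in $\F^k_{B/S}(w)\otimes\F^l_S(v)$ with $v<\gamma(S)$. Here $B/S$ is $B$ with $S$ collapsed to a point $\xi$. For plain words $x$ on $S$, we require that $P_S(x)$ be translation invariant, and that $P_S(L(-1)x)=\partial_\xi P_S(x)$ if $L(-1)x$ has weight $<\gamma(S)$. Principal parts are \emph{compatible} if, for nested or disjoint $S$ and $S'$, the double expansions of $P_S$ and $P_{S'}$ agree in weights $<\gamma(S)$ on $S$ and $<\gamma(S')$ on $S'$.

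\begin{prop}\label{prop:ext}
Let $L=\sum_{i\in B}\Delta_i\psi_i+w\psi_\infty-\sum\gamma(S)\delta_S$, and assume that $L-\kappa$ is ample. Given compatible principal parts, there exists a translation invariant $F\in\F_B^k(w)$ whose expansion on each $S$ equals $P_S$ in weights $<\gamma(S)$.
\end{prop}

\begin{proof}
Fix distinct $a,b\in B$, and restrict to $z_a=1$, $z_b=0$. This identifies translation invariant blocks with the sections of moderate growth of a unitary local system $\E$ on $\mathcal M_{0,B\sqcup\{\infty\}}$. A term of weight $v$ on $S$ has order $v-\Delta_S$ along $\delta_S$, except that the order is $v-\Delta_S-(w-\Delta_B)$ if $a,b\in S$. Let $\alpha_S$ be this order for $v=\gamma(S)$. By \eqref{eq:psi}, we have $-\sum\alpha_S\delta_S=L$.

Let $\E^{\rm mer}$ be the sheaf of all sections of moderate growth. Take one of the points of $S$ as the center $\xi$. Then $P_S$ becomes a section of $\E^{\rm mer}$ near $\delta_S$. By the condition on $L(-1)$, its expansion about any center is again $P_S$ in weights $<\gamma(S)$.

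Two divisors $\delta_S,\delta_{S'}$ meet only if $S,S'$ are nested or disjoint. In that case, compatibility says that $P_S$ and $P_{S'}$ have the same monomials with $\nu_S<\alpha_S$ and $\nu_{S'}<\alpha_{S'}$. So the $P_S$ define a global section of $\E^{\rm mer}/\E^{\geq\alpha}$. It lifts to $\E^{\rm mer}$ by Lemma~\ref{lm:vanish}.
\end{proof}

\section{Construction of the correlation functions}

We now choose the generating fields, and then construct their correlation functions by induction on the size, see Theorem~\ref{thm:Z}.

\subsection{Generators}

For a nonempty labelled set $B$, let $\J_B^k(w)$ be the space of symmetric translation invariant blocks in $\F_B^k(w)$ which have weights $\geq\log\sz S$ on every nonempty $S\subseteq B$. It vanishes unless $\sz B\leq e^w$. It is finite-dimensional, since for $|B|\geq2$ it consists of sections of a vector bundle on $\Mb_{0,B\sqcup\{\infty\}}$.

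\begin{df}
The \emph{generators} are the following labels.
\begin{enumerate}
\item For each $k\in\Lambda$, we take four pairs of distinct labels $\phi,\phi^\vee$, of sectors $k,\bar k$ and of equal weight $\geq N$. We call them \emph{seeds}. We choose the weights so that only finitely many seeds lie below any bound.
\item Let $B$ run over the isomorphism classes of sets labelled by generators, with $|B|\geq2$. For each element $F$ of a basis of each $\J_B^k(w)$, we take a new label $\phi_F$ of sector $\bar k$ and weight $w$.
\end{enumerate}
\end{df}

In (2), every label $\phi$ in $B$ satisfies $e^{\Delta_\phi}\leq e^w-e^N$. So the recursion is well founded, and only finitely many generators lie below any given weight. From now on, all contents are labelled by generators. Only finitely many of them lie below any given size. The size $\sz x$ of a word is the size of its content.

\begin{df}
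A word $x$ of weight $w$ is \emph{low} if $e^w<\sz x$. Let $Q_B$ be the quotient of $W_B$ by the span of the low words and of all composite words $u(x,y_1,\dots,y_n)$ with $x$ low.
\end{df}

The space $Q_B$ is a Virasoro module, and $Q_\emptyset$ is the simple Virasoro VOA.

\begin{lm}\label{lm:Q}
Let $B\neq\emptyset$. Then $Q_B$ is a direct sum of simple Verma modules, with finite-dimensional weight spaces. Evaluation identifies $\J^k_B(w)$ with the dual of the space of primary vectors of $Q_B$ of sector $k$ and weight $w$.
\end{lm}

\begin{proof}
Let $\mathcal A\subset\F_B^k(w)$ consist of the symmetric blocks with weights $\geq0$ on all subsets. Such a block is a polynomial in $\sum z_i$ whose coefficients are admissible blocks of weights in $[0,w]$. So $\mathcal A$ is finite-dimensional. A plain word which vanishes on $\mathcal A$ is null. By (W1), the weight spaces of $W_B$ are therefore finite-dimensional.

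The weights of $Q_B$ are at least $\log\sz B>0$. Verma modules of positive weight are simple for $c>1$ \cite{KR87}, and $L(0)$ acts semisimply. Hence $Q_B$ is a direct sum of such modules.

Let $F\in\J^k_B(w)$. It vanishes whenever a low plain word is inserted. By (W2) and induction, this remains true in the presence of $\omega$-points. By (W1), every low word is a combination of descendants of low plain words. So $F$ defines a functional on $Q_B$, which vanishes on descendants by (W2).

Conversely, consider a functional on $Q_B$ which vanishes on descendants. It is determined by its restriction to plain words, and this restriction is evaluation at some $F\in\mathcal A$. Since $F$ annihilates the image of $L(-1)$ and all composites with a low word, it lies in $\J_B^k(w)$.
\end{proof}

For each $B$, choose a subspace $H_B\subseteq W_B$, graded by sector and weight, which maps isomorphically onto $Q_B$. Put $H=\bigoplus_BH_B$. Its weight space $H(w)$ is finite-dimensional and involves only sizes $\leq e^w$.

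\subsection{The inductive conditions}

We shall construct admissible vacuum blocks $Z_I$ with three properties. The first two are as follows.
\begin{enumerate}
\item[(Z1)] $Z_\emptyset=1$. For $|I|\in\{1,2\}$, we have $Z_I\neq0$ if and only if $I$ is a pair of seeds $\{\phi,\phi^\vee\}$.
\item[(Z2)] Let $\phi_F$ be a generator with $F\in\J_B^k(w)$, and let $\sz{B'}\leq\sz B$. The block $Z(\phi_F^\infty,\dots)$ on $B'$ equals $F$ if $B'=B$, and is zero otherwise.
\end{enumerate}
These prescriptions do not conflict. Indeed, if (Z2) applies to two different points of $I$, comparison of sizes shows that $|I|=2$, and then it prescribes zero.

\begin{lm}\label{lm:nondeg}
If $Z_I$ is given for $\sz I\leq2e^w$ and satisfies \textup{(Z1)} and \textup{(Z2)}, then the form \eqref{eq:form} is non-degenerate on $H(w)$.
\end{lm}

\begin{proof}
Write $H(w)=H^0\oplus H^1\oplus H^2$. Here $H^0$ comes from the empty content and single seeds, $H^1$ from single generators $\phi_F$, and $H^2$ from contents with $|B|\geq2$. By (Z1), the form is non-degenerate on $H^0$, and $H^1$ is orthogonal to $H^0\oplus H^1$.

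By (Z2) and Lemma~\ref{lm:Q}, the Verma modules of the $\phi_F$ attached to $B$ pair perfectly with $H_B$. They are orthogonal to every other $H_{B'}$ with $\sz{B'}\leq\sz B$. So the pairing of $H^1$ with $H^2$ is block triangular and perfect. The lemma follows.
\end{proof}

For a word $x$ of weight $w$, we can thus define $rx\in H(w)$ by requiring that $x-rx$ be orthogonal to $H(w)$. This uses $Z_I$ only for $\sz I\leq\max(\sz x,e^w)+e^w$. If $x$ is low, then $rx$ involves only sizes smaller than $\sz x$. The third property is the following.
\begin{enumerate}
\item[(Z3)] If $x$ and $y$ are low words of the same weight, then $\pr yx=\pr y{rx}$.
\end{enumerate}
The right-hand side involves only sizes smaller than $\sz x+\sz y$. It equals $\pr{ry}{rx}$, so the condition is symmetric in $x$ and $y$.

\begin{lm}\label{lm:stable}
Suppose that $Z_I$ is given for $\sz I<s$ and satisfies \textup{(Z1)--(Z3)}. Let $x$ be a low word of weight $w$ with $\sz x+e^w<s$. Then $Z(x-rx,y_1,\dots,y_n)=0$ whenever $\sz x+\sum\sz{y_j}<s$.
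\end{lm}

\begin{proof}
We use induction on the total size. It suffices to prove $\pr y{x-rx}=0$ for a word $y$ of weight $w$ with $\sz x+\sz y<s$. This holds by (Z3) if $y$ is low, and by definition if $y\in H$. So we may assume that $\sz y\leq e^w$ and $y=u(y',\dots)$, where $y'$ is low of some weight $w'$. Then
\[
e^{w'}<\sz{y'}\leq\sz y\leq e^w<\sz x.
\]
In particular, $ry'$ is defined. Put $\tilde y=u(ry',\dots)$, and write
\[
\pr y{x-rx}=\pr{y-\tilde y}{x}-\pr{y-\tilde y}{rx}+\pr{\tilde y}{x-rx}.
\]
The last two terms have smaller total size, so they vanish by induction. In the first term, combine everything except $y'-ry'$ into a single word of weight $w'$. That word has size at least $\sz x>e^{w'}$, so it is low. Hence the first term vanishes by (Z3).
\end{proof}

\subsection{Existence}

\begin{thm}\label{thm:Z}
There exist admissible vacuum blocks $Z_I$, for all contents $I$, which satisfy \textup{(Z1)--(Z3)}.
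\end{thm}

\begin{proof}
Let $s=\sz I$, and assume that the blocks of size less than $s$ have been constructed. A low word whose content has at most one point is null. Thus (Z3) concerns only the subsets $S$ with $2\leq|S|\leq|I|-2$. If $|I|\leq3$, we put $Z_I=0$ unless (Z1) or (Z2) requires otherwise.

Let $|I|\geq4$, and let $\gamma$ be as in Lemma~\ref{lm:ample}. We must arrange that
\begin{equation}\label{eq:want}
Z_I(x,\dots)=Z(rx,\dots)
\end{equation}
for all words $x$ of content $S$ and weight $v<\gamma(S)$. Here the dots stand for words of total content $I\setminus S$. The right-hand side is already defined. We check that these requirements are consistent.

First let $\tilde x$ have weight $v<\gamma(S)$ and size less than $\sz S$. Every word $y$ of content $I\setminus S$ and weight $v$ is low. Applying Lemma~\ref{lm:stable} to $y$ gives
\[
\pr y{\tilde x}=\pr{ry}{\tilde x}=\pr{ry}{r\tilde x}=\pr y{r\tilde x}.
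\]
Hence $Z(\tilde x,\dots)=Z(r\tilde x,\dots)$.

Now suppose that $x=u(x',\dots)$, where $x'$ has content $S'\subseteq S$ and weight $<\gamma(S')$. Put $\tilde x=u(rx',\dots)$. By Lemma~\ref{lm:stable}, $x-\tilde x$ is orthogonal to $H(v)$. So $rx=r\tilde x$, and
\begin{equation}\label{eq:nested}
Z\bigl(r\,u(x',\dots),\dots\bigr)=Z\bigl(u(rx',\dots),\dots\bigr).
\end{equation}
The case $S'=S$ shows that
\begin{equation}\label{eq:Ln}
Z(rL(n)x,\dots)=Z(L(n)rx,\dots)
\end{equation}
whenever $x$ and $L(n)x$ have weights $<\gamma(S)$. Finally, if $x'$ has content $S'$ disjoint from $S$ and weight $<\gamma(S')$, then Lemma~\ref{lm:stable} gives
\begin{equation}\label{eq:disjoint}
Z(rx,x',\dots)=Z(rx,rx',\dots)=Z(x,rx',\dots).
\end{equation}

Write $I=B'\sqcup\{\phi\}$. By the symmetry of (Z3), it suffices to treat $S\subsetneq B'$. For plain $x$, put $P_S(x)=Z(\phi^\infty,rx,B'\setminus S)$. This is a finite sum of tensors, since $r$ is zero in negative weights and is given by finitely many blocks in each weight. By \eqref{eq:nested}--\eqref{eq:disjoint}, the $P_S$ are compatible principal parts.

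By Lemma~\ref{lm:ample} and Proposition~\ref{prop:ext}, there is a vacuum block $Z_I$ with these principal parts. If (Z2) applies to $I$, we take $\phi=\phi_F$. Then all $P_S$ vanish by (Z2) for smaller sizes, so we may take for $Z_I$ the prescribed block.

We now have \eqref{eq:want} for plain words, with $\phi$ at $\infty$. By M\"obius covariance and \eqref{eq:Ln} for $n=1$, it holds for all positions of $\phi$. By (W2) and \eqref{eq:Ln}, inserting $\omega$ on both sides produces rational functions with the same poles and polar parts. So \eqref{eq:want} holds with any number of $\omega$-points among the dots. Expanding at $x$ and using \eqref{eq:Ln} once more gives it for descendants of $x$, and hence for all words.

Since $r=0$ in negative weights, $Z_I$ has weights $\geq0$ on all subsets. The conditions \eqref{eq:want} are affine and invariant under the label-preserving permutations of $I$. Averaging makes $Z_I$ symmetric, and hence admissible.
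\end{proof}

\section{The VOA and its intertwining operators}\label{sec:voa}

In this section, we deduce Theorem A from Theorem~\ref{thm:Z}.

Let $M$ be the quotient of $\bigoplus_BW_B$ by the radical of \eqref{eq:form}, and let $M^k$ be its part of sector $k$. Composition of words and the correlation functions $Z$ descend to $M$. By Lemma~\ref{lm:stable}, every low word $x$ equals $rx$ in $M$. By induction on the size, every word equals an element of $H$ of no larger size. By Lemma~\ref{lm:nondeg}, the map $H\to M$ is therefore bijective. Moreover, the size defines a filtration of $M$ by Virasoro submodules, with
\begin{equation}\label{eq:gr}
M_{\leq\sigma}/M_{<\sigma}\cong\bigoplus_{\sz B=\sigma}Q_B.
\end{equation}
In particular, the weight spaces of $M$ are finite-dimensional. In weights less than $N$, only the Virasoro VOA $Q_\emptyset\subset M^0$ contributes.

\begin{proof}[Proof of Theorem A]
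Let $m_1,\dots,m_n\in M$ be homogeneous, and let $f\in\Hom(X_z,X_k)$. Let $u_w$ be the word $F\mapsto F(f;z)$ of weight $w$. Define
\[
\Phi_f(m_1,\dots,m_n;z)=\bigl(u_w(m_1,\dots,m_n)\bigr)_w\in\prod_wM^k_w.
\]
Every $\chi\in(M^k_w)^*$ has the form $\pr y{\cdot}$. So $\chi(\Phi_f(m_1,\dots,m_n;z))$ is a coefficient of a correlation function, and hence a block. Its cluster expansions are given by composite words. We also have $\Phi_f(\dots;z+t)=e^{tL(-1)}\Phi_f(\dots;z)$ for a translation by $t$. Put
\[
\Y_f(m_1,z)m_2=\Phi_f(m_1,m_2;z,0).
\]

Consider the block $\chi(\Phi_h(m_1,m_2,m_3;z_1,z_2,0))$. For $h=f\circ(\id\otimes g)$, its expansion in the cluster $\{2,3\}$ is the product in (1). This is a Laurent series in $z_2$ up to a fractional power, so it converges absolutely for $0<|z_2|<|z_1|$. For $h=f'\circ(g'\otimes\id)$, its expansion in the cluster $\{1,2\}$ about $z_2$ is the iterate in (1), and converges absolutely for $0<|z_1-z_2|<|z_2|$. Longer products and iterates converge in the same way. This proves (1). Formula (2) follows from a half-turn and a translation.

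Put $V=M^0$, with the empty word as vacuum and $\omega$ as conformal vector. Define $Y_{M^k}=\Y_{\id}$. If $m_1\in V$, the above block is single valued and of moderate growth in $z_1$. So it is rational in $z_1$, with poles only at $0$, $z_2$ and $\infty$. Its three expansions are the three terms of the Jacobi identity, which follows from the residue theorem. The Virasoro and $L(-1)$-derivative axioms follow from (W1) and (W2). The vacuum axioms hold because inserting the empty word does not change a block. Thus $V$ is a VOA of CFT-type, the $M^k$ are ordinary modules, and the $\Y_f$ are intertwining operators.

Next we show that $M^k$ is irreducible. Let $m\in M^k$ and $\chi\in(M^k)'$ be nonzero and homogeneous. Choose homogeneous $m'\in M^k$ with $\chi(m')\neq0$, and homogeneous $y\in M^{\bar k}$ with $Z(y,m)\neq0$. Consider
\begin{equation}\label{eq:zigzag}
\chi\Bigl(Y_{M^k}\bigl(\Y_{\ev_{\bar k}}(m',1-z)y,\,z\bigr)m\Bigr).
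\end{equation}
By (1), its continuation to small $z>0$ is a sum of products of intertwining operators. By rigidity, $\id\otimes\ev_k$ occurs with a nonzero coefficient in the decomposition of $\ev_{\bar k}\otimes\id$. The vacuum spans the whole weight zero space of $M$. Hence the coefficient of $z^{-\mathrm{wt}\,y-\mathrm{wt}\,m}$ in \eqref{eq:zigzag} is nonzero. So $\chi$ does not vanish on the submodule generated by $m$, and $M^k$ is irreducible.

Suppose that $M^k\cong M^l$ with $l\neq k$. Then \eqref{eq:zigzag} can also be computed in $M^l$. Since $X_0$ does not occur in $X_{\bar k}\otimes X_l$, the same coefficient would be zero. So the $M^k$ are pairwise non-isomorphic.

Finally, $V$ is simple and $V_1=0$, so $V$ is self-dual \cite{Li94}. The nonzero intertwining operator $\Y_{\ev_k}$ then gives $(M^k)'\cong M^{\bar k}$.
\end{proof}

\begin{remark}\label{rem:growth}
Any two distinct generators of sector $0$ and weight $\leq n$ give rise to a generator of sector $0$ and weight $n+1$. So $\dim V_n$ grows at least doubly exponentially. In particular, $V$ is not strongly finitely generated, and hence not $C_2$-cofinite.
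\end{remark}

\section{Fusion rules and the braided tensor structure}\label{sec:fusion}

We now prove Theorem B. Fix nonzero sectors $k_1,k_2,k_3$ and real points $z_1>z_2>z_3$. Choose distinct generators $\phi_s\in M^{k_s}$ of weights $\Delta_s$, and put $\Delta=\max\Delta_s$.

\subsection{Fields with a prescribed leading action}

\begin{lm}\label{lm:quadric}
Let $b_p\geq0$ for $p\in I$. On $\Mb_{0,I\sqcup\{\infty\}}$, the class $b\psi_\infty-\sum b_p\delta_{I\setminus p}$ is nef if $|I|=3$ and $\sum b_p\leq b$, or if $|I|\geq4$ and $2b_p\leq b$ for all $p$.
\end{lm}

\begin{proof}
The first case is a degree count on $\mathbb P^1$. In the second case, consider Kapranov's morphism to $\mathbb P^{|I|-2}$, given by the sections $z_i-z_j$ of $\psi_\infty$ \cite{K93}. The divisor $\delta_{I\setminus p}$ is the fiber over the point at which all $z_i$ with $i\neq p$ coincide. On a curve in this fiber, $\delta_{I\setminus p}$ has nonpositive degree, and the other classes have degree zero.

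On any other curve, some quadric $(z_i-z_j)(z_l-z_m)$ with four distinct indices is not identically zero. This quadric vanishes on every $\delta_{I\setminus p}$. Hence $2\deg\psi_\infty\geq\sum_p\deg\delta_{I\setminus p}$, and all these degrees are nonnegative.
\end{proof}

\begin{prop}\label{prop:interp}
Let $R\subseteq\{1,2,3\}$, and let $w\geq24\Delta+12$ be an integer. For $s\in R$, let $d_s$ be an integer, and let $m_s\in M^{k_s}$ be zero or primary of weight $\Delta_s+d_s$. Assume that $\pr{\phi_t}{m_s}=0$ for all $s,t\in R$, and that one of the following holds.
\begin{enumerate}
\item[(a)] $|R|=2$ and $d_s\leq w/4$.
\item[(b)] $|R|=3$, $\Delta+1\leq d_s\leq2w/5$, and $d_1+d_2+d_3=w-1$. At the points $z_1,z_2,z_3$, with $\epsilon_s=\prod_{t\neq s}(z_s-z_t)^{w-d_t-1}$, we have
\begin{equation}\label{eq:res}
\epsilon_1Z(m_1,\phi_2,\phi_3)+\epsilon_2Z(\phi_1,m_2,\phi_3)+\epsilon_3Z(\phi_1,\phi_2,m_3)=0.
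\end{equation}
Also $Z(m_s,\phi_t,\phi_u)=0$ whenever $s,t,u$ are not all distinct and $d_s+d_t+d_u\geq w-1$.
\end{enumerate}
Then there exists $a\in V_w$, zero or primary, such that
\[
Y(a,z)\phi_s=m_sz^{d_s-w}+O(z^{d_s-w+1})\qquad\text{for all }s\in R.
\]
\end{prop}

\begin{proof}
Put $w_s=\Delta_s+d_s$. By the Virasoro Ward identities, it suffices to arrange that
\begin{equation}\label{eq:couple}
\pr y{Y(a,1)\phi_s}=\pr y{m_s}
\end{equation}
for all primary $y\in M^{\bar k_s}$ of weight $\leq w_s$. Up to a nonzero factor depending only on sectors and weights, the left-hand side is the three-point coefficient of $Z(a^\infty,y,\phi_s)$.

We start from $a=0$ and use induction on $\sigma=\sz y+\sz{\phi_s}$. There are finitely many steps. Suppose that \eqref{eq:couple} holds below $\sigma$. By \eqref{eq:gr}, the errors at $\sigma$ are functionals on the primary vectors of $Q_{I\setminus p}$ of weight $\leq w_s$. Here $I$ has size $\sigma$, and $p\in I$ has label $\phi_s$ with $s\in R$. There is no error unless $\log\sz{I\setminus p}\leq w_s$. When this inequality holds, we call $p$ \emph{special}.

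By (Z2), adding generators $\phi_F$ to $a$ changes the block $Z(a^\infty,\dots)$ on $I$ by an arbitrary element of $\J_I^0(w)$. It changes nothing on the other contents of size $\leq\sigma$. So we may treat each $I$ separately. Note that $|I|\geq2$, since $k_s\neq0$.

\emph{Case 1: $|I|=2$.} If both labels are among the $\phi_t$ with $t\in R$, we make the block on $I$ zero. This gives \eqref{eq:couple} by hypothesis. Otherwise the two labels are distinct, and there is at most one condition. If there is one, then $\J_I^0(w)$ is one-dimensional and we can meet it.

\emph{Case 2: \textup{(b)} holds and $I=\{\phi_s,\phi_t,\phi_u\}$.} Fix the positions of these three points. Then a candidate for $Z(a,\phi_s,\phi_t,\phi_u)$ is a vector-valued rational function of the position $z$ of $a$, which is $O(z^{-2w})$ at $\infty$. We want its pole at $\phi_s$ to have order at most $w-d_s$, with leading coefficient $Z(m_s,\phi_t,\phi_u)$, and likewise at the other two points.

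The numerator of such a function has degree at most $w-d_s-d_t-d_u$. If this number is at least $2$, any three leading coefficients can be attained. If $s,t,u$ are distinct, it equals $1$, and the only condition is \eqref{eq:res}. In the remaining cases all leading coefficients vanish, and we take zero. After symmetrizing, we obtain the desired block $F_0$.

A low word on two of the three points has weight $<\Delta+1$. In $M$ it equals a combination of words of smaller size. By induction, the current block $Z(a^\infty,\dots)$ vanishes on it, and so does $F_0$. Their difference therefore lies in $\J_I^0(w)$, and we can replace the current block by $F_0$. This gives \eqref{eq:couple} for $I$.

\emph{Case 3: all other $I$.} Fix a special point $p$ with label $\phi_s$, a weight $v\leq w_s$, and a nonzero $G\in\J^{\bar k_s}_{I\setminus p}(v)$. We apply Proposition~\ref{prop:ext} to $I$, in sector $0$ and weight $w$. Take $\gamma(I\setminus p)=v+1$. For every other special point $q$, with label $\phi_t$, take $\gamma(I\setminus q)=w_t+1$. For all remaining $S$, take $\gamma(S)=\log\sz S$. The principal part at $I\setminus p$ has the single coefficient $G$, and all other principal parts are zero. They are compatible by the definition of $\J$.

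Put $g=\log\sz I$. The class $L$ is the sum of the class of Lemma~\ref{lm:ample}, formed with weight $g$ at $\infty$, and a class
\[
(w-g)\psi_\infty-\sum_{q\text{ special}}b_q\delta_{I\setminus q}.
\]
Since $\log\sz{I\setminus q}\geq g-\Delta$, we have $0\leq b_q\leq\max_td_t+2\Delta+1-g$. Hence $2b_q\leq w-g$, and $3b_q\leq w-g$ under (a). Under (b), a set $I$ with three points has at most two special points in the present case. So this class is nef by Lemma~\ref{lm:quadric}, and $L-\kappa$ is ample.

The resulting block, after symmetrization, lies in $\J_I^0(w)$. It changes the error for $\phi_s$ by a nonzero multiple of $G$ in weight $v$, and does not change it in lower weights. It does not change the errors for the other labels. By Lemma~\ref{lm:Q}, we can thus remove all errors in increasing order of $v$.
\end{proof}

\subsection{Three-point conformal blocks}

Let $\tau:M^{k_1}\otimes M^{k_2}\otimes M^{k_3}\to\C$ be a conformal block of $V$ on $(\mathbb P^1,z_1,z_2,z_3)$. For a primary $a\in V_w$, let $Y(a,z-z_s)$ act in the $s$-th argument of $\tau$. The three resulting series are the expansions of one rational function, which has poles only at the $z_s$ and is $O(z^{-2w})$ at $\infty$.

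Put $U=\Hom(X_{k_1}\otimes X_{k_2}\otimes X_{k_3},X_0)$. Each $f\in U$ gives a conformal block $\tau_f=Z(\cdot,\cdot,\cdot)(f;z_1,z_2,z_3)$.

\begin{thm}\label{thm:blocks}
Every conformal block $\tau$ equals $\tau_f$ for some $f\in U$.
\end{thm}

\begin{proof}
Write $\tau^1(m)=\tau(m,\phi_2,\phi_3)$, and define $\tau^2,\tau^3$ similarly. Suppose that the $m_s$ satisfy the hypotheses of Proposition~\ref{prop:interp}(b), and let $a$ be the resulting vector. Multiply its rational function by $\prod(z-z_t)^{w-d_t-1}$, which has degree $2w-2$. The residue theorem gives
\begin{equation}\label{eq:ward}
\epsilon_1\tau^1(m_1)+\epsilon_2\tau^2(m_2)+\epsilon_3\tau^3(m_3)=0.
\end{equation}

\emph{Step 1: primary vectors of large weight.} Let $d$ be large. For a primary $m\in M^{k_1}$ of weight $\Delta_1+d$ and an unordered pair $t,u\in\{1,2,3\}$, put
\[
\pi_{tu}(m)=Z(m^\infty,\phi_t,\phi_u)\in\J^{\bar k_1}_{\{\phi_t,\phi_u\}}(\Delta_1+d).
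\]
By (Z2), the six maps $\pi_{tu}$ are jointly surjective. The target of $\pi_{23}$ is $U^*$.

Take $m_2=m_3=0$ and $(d_1,d_2,d_3)=(d,d+1,d+2)$. Then \eqref{eq:ward} shows that $\tau^1$ vanishes on $\ker\pi_{23}\cap\ker\pi_{33}$. With $(d,d+2,d+1)$, it vanishes on $\ker\pi_{23}\cap\ker\pi_{22}$. By joint surjectivity, it vanishes on $\ker\pi_{23}$. So there is a unique $f_1(d)\in U$ with $\tau^1=\tau^1_{f_1(d)}$ on the primary vectors of weight $\Delta_1+d$. Define $f_2(d)$ and $f_3(d)$ in the same way.

Now let $d_s\in\{d,d+1\}$, and let $\lambda_s\in U^*$ satisfy $\sum\epsilon_s\lambda_s=0$. Choose $m_s$ whose three-point function with the other two generators is $\lambda_s$, and whose other five components vanish. Then \eqref{eq:ward} gives $\sum\epsilon_s\lambda_s(f_s(d_s))=0$. Hence $f_1(d_1)=f_2(d_2)=f_3(d_3)$. So all $f_s(d)$ with $d$ large are equal to a single $f\in U$.

We replace $\tau$ by $\tau-\tau_f$. Then each $\tau^s$ vanishes on all primary vectors of weight above some $v_0$, and hence on their descendants.

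\emph{Step 2: the remaining primary vectors.} Let $m\in M^{k_1}$ be primary and orthogonal to $\phi_1$ and $\phi_2$. Apply Proposition~\ref{prop:interp}(a) with $R=\{1,2\}$, $m_1=m$, $m_2=0$, $\Delta_2+d_2\geq v_0$, and $w$ large. The coefficients of $Y(a,z)\phi_2$ lie in the Virasoro submodule generated by primary vectors of weight above $v_0$. So the rational function attached to $a$ has zero expansion at $z_2$, and vanishes identically. Its leading coefficient at $z_1$ gives $\tau^1(m)=0$.

Thus $\tau^1=\pr y{\cdot}$ on primary vectors, for some $y\in\C\phi_1+\C\phi_2$. Using $R=\{1,3\}$ as well, we get $y\in\C\phi_1$. Neither $f$ nor $\tau^1$ depends on $\phi_1$. Since there are at least four generators in each sector, we can replace $\phi_1$ by another one. Therefore $y=0$, and $\tau(\cdot,\phi_2,\phi_3)=0$.

A nonzero intertwining operator among irreducible modules does not annihilate a pair of nonzero vectors \cite[Proposition~11.9]{DL93}. Hence $\tau=0$.
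\end{proof}

\subsection{Comparison with the tensor structure of Huang-Lepowsky-Zhang}

\begin{proof}[Proof of Theorem B]
Let $\phi\in M^i$ and $\phi'\in M^j$ be distinct generators. For large $w$, the space $\J^k_{\{\phi,\phi'\}}(w)$ is dual to $\Hom(X_i\otimes X_j,X_k)$. By (Z2), pairing $\Y_f(\phi,z)\phi'$ with the corresponding generators $\phi_F$ recovers $f$. So \eqref{eq:Yf} is injective.

Its target is isomorphic to the space of three-point conformal blocks of $M^{\bar k},M^i,M^j$, see \cite[Section~2.4]{CL26}. If $i,j,k\neq0$, Theorem~\ref{thm:blocks} bounds its dimension by
\[
\dim\Hom(X_{\bar k}\otimes X_i\otimes X_j,X_0)=\dim\Hom(X_i\otimes X_j,X_k).
\]
If one of the three modules is $V$, the same bound follows from Schur's lemma and Theorem A. So \eqref{eq:Yf} is bijective.

By Theorem A, the functor $\mathsf F(X)=\bigoplus_k\Hom(X_k,X)\otimes M^k$ is an equivalence of abelian categories $\CC\to\DD$. Let $f$ and $f^\vee$ run over dual bases of $\Hom(X_i\otimes X_j,X_k)$ and $\Hom(X_k,X_i\otimes X_j)$, for all $k$. Since \eqref{eq:Yf} is bijective, $\sum f^\vee\otimes\Y_f$ is universal among the intertwining operators from $M^i$ and $M^j$ to objects of $\DD$. Hence
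\[
M^i\boxtimes_{P(z)}M^j=\mathsf F(X_i\otimes X_j).
\]

The associativity isomorphism of \cite{HLZ} is characterized by the property that it carries the product of two universal intertwining operators to their iterate. By Theorem A(1), it exists and is the image of the associativity constraint of $\CC$. The braiding of \cite{HLZ} is characterized by the skew-symmetry formula, see also \cite[Section~4.5]{CL26}. By Theorem A(2), it is $\mathsf F(\beta)$. The unit constraints are given by $Y_{M^k}=\Y_{\id}$, and the twist is $e^{2\pi iL(0)}=\theta_k$. All coherence axioms are therefore inherited from $\CC$, and $\mathsf F$ is an equivalence of ribbon categories.
\end{proof}

\end{document}
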